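\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm,algorithmic}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\DeclareMathOperator{\cost}{\mathtt{cost}}
\DeclareMathOperator{\opt}{\mathtt{opt}}
\DeclareMathOperator{\key}{\mathtt{key}}

\title{Fully Dynamic $k$-Clustering with Constant Recourse\\ in $\tilde O(k)$ Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to maintain an $O(1)$-approximate $k$-median or $k$-means solution in a general metric space, under point insertions and deletions, while changing only $O(1)$ centers per update. Each update takes $O(k\log n+\log^2 n)$ time. Both bounds hold in the worst case and do not depend on the aspect ratio $\Delta$, and the algorithm works against an adaptive adversary. The best previous recourse bounds were $O(\log^2\Delta)$ amortized and $O(\log^3\Delta)$ in the worst case. We also give a deterministic algorithm with constant approximation ratio, constant worst-case recourse and $O(kn^{\gamma})$ worst-case update time, for every constant $\gamma>0$.
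\end{abstract}

\section{Introduction}

Metric clustering asks us to represent a data set by a few of its members. We are given a set $U$ of points in a metric space $(X,d)$, an integer $k\ge1$ and a constant $p\ge1$. We look for a set $S\subseteq U$ of at most $k$ \emph{centers} that minimizes $\sum_{x\in U}d(x,S)^p$. This is the $(k,p)$-clustering problem, and the cases $p=1$ and $p=2$ are $k$-median and $k$-means.

We study the \emph{fully dynamic} version. The set $U$ starts empty, and each \emph{update} inserts or deletes one point. The algorithm knows an upper bound $n\ge\max\{k,2\}$ on $|U|$ and must hold an explicit solution after every update. It is judged by its approximation ratio, its \emph{update time}, and its \emph{recourse}, which is the number of centers that enter or leave the solution in one update.

\paragraph{Our Contributions.} Our main result is that constant recourse is possible in the worst case, together with near-optimal update time.

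\begin{theorem}\label{thm:main}
For all constants $p,c\ge1$, there is a randomized fully dynamic algorithm for $(k,p)$-clustering in general metric spaces with $O(1)$ worst-case recourse and $O(k\log n+\log^2n)$ worst-case update time. After each update, its solution is $O(1)$-approximate with probability at least $1-n^{-c}$.
\end{theorem}

Feasibility and the bounds on time and recourse hold for every outcome of the random choices. The adversary may see the entire state of the algorithm before choosing the next update. No bound depends on the aspect ratio or on the number of updates. Randomness is used only to shrink the input, and we can dispense with it at a cost in time.

\begin{theorem}\label{thm:det}
For all constants $p\ge1$ and $\gamma>0$, there is a deterministic $O(1)$-approximate fully dynamic algorithm for $(k,p)$-clustering with $O(1)$ worst-case recourse and $O(kn^\gamma)$ worst-case update time. It allows the points to have arbitrary positive weights.
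\end{theorem}

Table~\ref{tab} lists the earlier results. Improving on Henzinger and Kale~\cite{HK20}, Bhattacharya, Costa, Lattanzi and Parotsidis~\cite{BCLP23} obtained $\tilde O(k)$ amortized update time, but they need $\tilde O(k^2)$ time to extract a solution. Explicit solutions with small amortized recourse came in~\cite{BCGLP24,BCF25}. Fan~\cite{Fan26} recently obtained worst-case bounds, with recourse $O(\log^3\Delta)$. Constant recourse was known for $k$-center~\cite{LHGRJ24,FS25}. Grilnberger and Skarlatos~\cite{GS26} achieved it for that problem in $\tilde O(k)$ worst-case time, and asked for similar bounds for $k$-median and $k$-means. Theorem~\ref{thm:main} provides them. As far as we know, constant recourse was open for these two problems even with amortization and unlimited running time.

\begin{table}[ht]
\centering
\caption{Fully dynamic $O(1)$-approximation algorithms for $k$-median and $k$-means. Here $\epsilon>0$ is a constant, and $\tilde O(\cdot)$ hides logarithms of $n$ and $\Delta$ (in~\cite{Fan26}, also of the number of updates).}\label{tab}
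\smallskip
\begin{tabular}{llll}
\toprule
& Update time & Recourse & Type of bound\\
\midrule
\cite{BCLP23} & $\tilde O(k)$, and $\tilde O(k^2)$ per query & $O(k)$ & amortized\\
\cite{BCGLP24} & $\tilde O(k^{1+\epsilon})$ & $\tilde O(k^\epsilon)$ & amortized\\
\cite{BCF25} & $\tilde O(k)$ & $O(\log^2\Delta)$ & amortized\\
\cite{Fan26} & $\tilde O(k)$ & $O(\log^3\Delta)$ & worst-case\\
Theorem~\ref{thm:main} & $O(k\log n+\log^2n)$ & $O(1)$ & worst-case\\
Theorem~\ref{thm:det} & $O(kn^\gamma)$, deterministic & $O(1)$ & worst-case\\
\bottomrule
\end{tabular}
\end{table}

The approximation ratio and the recourse are optimal up to constant factors. The $\Omega(nk)$ lower bound for static $k$-median~\cite{MP02} forces update time $\Omega(k)$, so for $k\ge\log n$ the time in Theorem~\ref{thm:main} is within a factor $O(\log n)$ of optimal. A deterministic static $k$-median algorithm with running time $O(kn\delta)$ has approximation ratio $\Omega(\log n/(\log\log n+\log k+\log\delta))$~\cite{CF25}, so $n^\gamma$ cannot be replaced by $n^{o(1)}$ in Theorem~\ref{thm:det}. We do not settle whether the last factor $\log n$ is needed, or whether a single swap per update suffices, as it does for $k$-center~\cite{FS25}. Our constants are large and we have not optimized them.

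\paragraph{Our Techniques.} The algorithms of~\cite{BCF25,Fan26} follow a template of Fichtenberger, Lattanzi, Norouzi-Fard and Svensson~\cite{FLNS21}, and so does ours. Let the \emph{slack} $\sigma$ be, roughly, the number of centers that can be dropped at a constant-factor loss. Dropping them makes room to handle $\Omega(\sigma)$ updates lazily. If the centers are \emph{robust}, meaning well placed at all small distance scales, then $O(\sigma)$ swaps restore the approximation ratio afterwards. The expensive part is to restore robustness. The earlier algorithms store a certificate of robustness for each center, and their analyses allow one change to disturb certificates at each of the $\log\Delta$ scales.

We store no certificates. Our notion of robustness is a testable property of the current input, and we require it of a center only inside a ball whose radius is a fraction of the distance to the next center. These balls are disjoint, so each changed point or center lies in at most one of them. The difficulty is that removing one center can slightly enlarge the balls of many others, and all of these may then fail the test. Our key observation (Claim~\ref{cl:few}) is that a center which fails for this reason is far from half of the weight of its own cluster, and is therefore cheap to drop. By the definition of slack there are only $O(\sigma)$ such centers, so we can afford to replace them all. To turn this into a fast algorithm, we give deterministic subroutines that add, remove or replace a center in near-linear time, whatever the aspect ratio.

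Several supporting ideas come from earlier work. The two-sided stability of the optimum is from~\cite{BCF25}. Fan~\cite{Fan26} uses a slack that changes by at most one per update, background rebuilding followed by gradual migration, a worst-case projection of the centers onto the input, and overlapping summaries. We use versions of all four. Our randomized sparsifier is built on the sampling layers of~\cite{MP02,BCLP23}, which were given worst-case guarantees in~\cite{GS26}. We prove everything we need from these sources.

\section{Preliminaries}

The space $(X,d)$ is finite, of arbitrary size, and fixed in advance. We work on a real RAM. As in~\cite{BCF25,Fan26}, the distance between two points that have been inserted at some time, and its $p$-th power, are available in $O(1)$ time. Ties are broken by a fixed order on the points. Hidden constants may depend on $p$.

A \emph{weighted set} is a set $P\subseteq X$ with weights $w(x)>0$. An \emph{edit} changes the weight of one point arbitrarily, possibly from or to zero. For $S\subseteq X$ and $Q\subseteq P$, let $\cost(S,Q):=\sum_{x\in Q}w(x)d(x,S)^p$, and write $\cost(S)$ when $Q=P$. Let $\opt_j(P)$ be the least cost of a set $S\subseteq X$ with $|S|\le j$, with $\opt_j(P):=\infty$ for $j\le0$. Comparing against centers from all of $X$ only strengthens our guarantees. We write $B(x,r)$ for the closed ball in $X$, and $W(x,r):=w(P\cap B(x,r))$.

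For $s\in S$, the \emph{cell} $C_s$ consists of the points of $P$ whose nearest center is $s$. If $|S|\ge2$, let $\rho_S(s):=d(s,S\setminus\{s\})$. The \emph{private ball} of $s$ is the open ball of radius $\rho_S(s)/2$ around $s$. Private balls are pairwise disjoint, and the points of $P$ in the private ball of $s$ belong to $C_s$.

We use two standard facts. First, if $\pi(a)$ is the point of a set $Y$ nearest to $a$, called its \emph{projection} onto $Y$, then the triangle inequality gives
\begin{equation}\label{eq:proj}
d(x,\pi(a))\le 2d(x,a)+d(x,Y)\qquad\text{for all }x\in X.
\end{equation}
In particular, projecting centers onto $P$ multiplies the cost by at most $2^p$. Second, if $P$ and $P'$ agree outside a set $V$ of at most $r$ points, then
\begin{equation}\label{eq:lazy}
\cost(S\cup V,P')\le\cost(S,P)\qquad\text{and}\qquad\opt_{j+r}(P')\le\opt_j(P).
\end{equation}

\begin{definition}
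The \emph{slack} $\sigma(P)$ is the least integer $i\ge1$ with $\opt_{k-i}(P)>2\opt_{k+i}(P)$. Note that $\sigma(P)\le k$.
\end{definition}

\begin{lemma}\label{lem:slack}
Let $\sigma=\sigma(P)$.
\begin{enumerate}
\item[(a)] If $P'$ arises from $P$ by $r$ edits, then $|\sigma(P')-\sigma|\le r$.
\item[(b)] If $0\le i<\sigma$, then $\opt_{k-i}(P)\le2\opt_k(P)$ and $\opt_k(P)\le2\opt_{k+i}(P)$.
\item[(c)] If $L\ge1$ and $\opt_{k-i}(P)\le L\opt_k(P)$, then $i\le4\cdot3^pL\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:lazy}, $\opt_{k-\sigma-r}(P')\ge\opt_{k-\sigma}(P)>2\opt_{k+\sigma}(P)\ge2\opt_{k+\sigma+r}(P')$. Hence $\sigma(P')\le\sigma+r$, and (a) follows by symmetry. Part (b) follows from the definition, since $\opt_j$ is nonincreasing in $j$.

For (c) we interpolate between two solutions, in the spirit of~\cite{JV01}. We have $i<k$, and we may assume $i>\sigma$. Let $A$ and $Y$ attain $\opt_{k-i}$ and $\opt_{k+\sigma}$, and note that $|Y|>k-\sigma$. By~\eqref{eq:proj}, the projection $\pi(A)$ of $A$ onto $Y$ costs at most $3^p\opt_{k-i}$. Remove from $Y$ the $|Y|-k+\sigma$ centers of $Y\setminus\pi(A)$ whose cells are cheapest under $\pi(A)$. They form a fraction at most $(|Y|-k+\sigma)/(|Y|-k+i)\le2\sigma/i$ of $Y\setminus\pi(A)$. Therefore
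\[
\opt_{k-\sigma}\le\opt_{k+\sigma}+\frac{2\sigma}{i}\,3^pL\opt_k\le\Big(\frac12+\frac{2\cdot3^pL\sigma}{i}\Big)\opt_{k-\sigma}.
\]
Since $0<\opt_{k-\sigma}<\infty$, the bound on $i$ follows.
\end{proof}

We now define robustness. Fix $\lambda:=250$, $\Lambda:=2000$ and $\Gamma:=20\Lambda$.

\begin{definition}
For $\mu\in\{\lambda,\Lambda\}$, a point $o\in X$ is a \emph{$\mu$-peak at scale $D$} if $D>0$ and $W(o,D/\mu)>\frac12W(o,\mu D)$. We call $B(o,D/\mu)$ the \emph{core} of the peak and $B(o,\mu D)$ its \emph{hull}. The point $o$ \emph{attracts} $s$ if it is a $\Lambda$-peak at scale $d(o,s)$. A set $S$ is \emph{robust} for $P$ if $|S|\le1$, or if no $s\in S$ is attracted by a point of $P$ within distance $\rho_S(s)/\Gamma$ of $s$.
\end{definition}

Thus $o$ attracts $s$ when most of the weight around the two points is concentrated near $o$. Otherwise $s$ is about as good a center as $o$.

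\begin{lemma}\label{lem:serve}
If $o$ does not attract $s$ and $P\cap B(o,\Lambda d(o,s))\subseteq Q\subseteq P$, then $\cost(\{s\},Q)\le2(1+\Lambda)^p\cost(\{o\},Q)$.
\end{lemma}

\begin{proof}
Assume $D:=d(o,s)>0$. Every $x$ outside $B(o,D/\Lambda)$ has $d(x,s)\le(1+\Lambda)d(x,o)$. The points inside this ball are within $(1+\Lambda)D/\Lambda$ of $s$. They weigh no more than the points of $Q$ outside the ball, and each of those is farther than $D/\Lambda$ from $o$.
\end{proof}

\section{Our Algorithm}

This section proves the following theorem. In Section~\ref{sec:sparse} we apply it to a small summary of the input.

\begin{theorem}\label{thm:core}
Let $P$ be an initially empty weighted set that undergoes edits and has at most $m$ points, where $m\ge\max\{k,2\}$. A deterministic algorithm maintains a set $S\subseteq P$ with $|S|\le k$ and $\cost(S)=O(\opt_k(P))$, with $O(1)$ recourse and $O(m\log m)$ time per edit in the worst case.
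\end{theorem}

\subsection{The Static Subroutines}\label{sec:static}

A \emph{step} is a computation that takes $O(m\log m)$ time. The subroutines act on a weighted set $P$ and a working set $T\subseteq X$ of $O(m)$ centers. For each $x\in P\cup T$ we keep two balanced search trees, which order $P$ and $T$ by distance from $x$. The first also stores the weight and the size of each subtree. An edit of $P$, or a change of one center in $T$, takes one step. The weight of a ball around $x$, the $j$-th nearest point to $x$, and the two centers nearest to $x$ can each be found in $O(\log m)$ time. The three lemmas below are proved in Appendix~\ref{app:static}.

\medskip\noindent\textbf{Finding a robust center:} Algorithm~\ref{alg:center} walks to peaks at decreasing scales. Lines 5 and 6 serve only to make the walk fast.

\begin{algorithm}[ht]
\caption{\texttt{Center}$(x,R)$}\label{alg:center}
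\begin{algorithmic}[1]
\STATE $x_0\leftarrow x$ and $R_0\leftarrow2R$
\FOR{$i=0,1,2,\dots$}
\STATE If no $y\in P\cap B(x_i,R_i)$ is a $\lambda$-peak at scale $d(x_i,y)$, \textbf{return} $x_i$
\STATE Let $y_i$ be the farthest such point, and set $D_i\leftarrow d(x_i,y_i)$ and $R_{i+1}\leftarrow D_i/10$
\STATE Let $Z_{i+1}:=P\cap B(y_i,4R_{i+1})$ and $q(z):=\min\{r:|P\cap B(z,r)|>|Z_{i+1}|/2\}$
\STATE If $q(y_i)\le R_{i+1}/7$, let $x_{i+1}$ minimize $q$ on $P\cap B(y_i,2R_{i+1})$; otherwise $x_{i+1}\leftarrow y_i$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:center}
For $x\in P\cup T$ and $R>0$, \textup{\texttt{Center}}$(x,R)$ takes one step and returns a point $s$ with $d(x,s)\le4R$ that is attracted by no point of $B(x,R)\cup B(s,R)$.
\end{lemma}

\noindent\textbf{Adding centers:} Let $\Theta:=\Lambda^5$. For $x\in P$, put $r(x):=d(x,T)/\Theta$ and define the \emph{value} $v(x):=r(x)^p\,W(x,r(x))$. Choosing a ball of largest value is an idea of Mettu and Plaxton~\cite{MP00}.

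\begin{algorithm}[ht]
\caption{\texttt{Augment}$(T,j)$}\label{alg:augment}
\begin{algorithmic}[1]
\FOR{$a=1,\dots,3j$, as long as $\cost(T)>0$}
\STATE Let $x\in P$ maximize $v(x)$, and add \texttt{Center}$(x,2r(x))$ to $T$
\ENDFOR
\STATE \textbf{return} $T$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:augment}
For $T_0\ne\emptyset$ and $j\ge1$, \textup{\texttt{Augment}}$(T_0,j)$ takes $O(j)$ steps. Its output $T$ satisfies $\cost(T)=O(\cost(T_0\cup Y))$ for every $Y\subseteq X$ with $|Y|\le j$.
\end{lemma}

\noindent\textbf{Removing centers:} The \emph{reverse greedy} algorithm~\cite{CKY06} repeatedly removes from $T$ the center whose removal increases the cost the least. Each removal takes one step. For $t\ge1$, let $T_t$ be the first set of size at most $t$ in this sequence, which begins with $T$ itself. As in~\cite{CF25}, we gain by stopping early.

\begin{lemma}\label{lem:remove}
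Let $\sigma=\sigma(P)$ and $J\ge0$. If $1\le|T|\le k+J$ and $0\le i<\sigma/2$, then
$\cost(T_{k-i})=O\big((1+J/\sigma)^{1/4}\big)\cdot(\cost(T)+\opt_k(P))$.
\end{lemma}

\subsection{Our Dynamic Algorithm}

Let $M$ be a sufficiently large constant, $\beta:=(4\cdot3^p+1)M^2$ and $\epsilon:=1/(100\beta^2)$. The algorithm computes a sequence of \emph{checkpoints} $(P,S,\ell)$. Each consists of a snapshot $P$ of the input, a set of centers $S\subseteq X$, and an integer $\ell$ that estimates the slack.

\begin{invariant}\label{inv}
Every checkpoint $(P,S,\ell)$ satisfies:
\begin{enumerate}
\item[(i)] $|S|\le k-\lfloor\ell/(3\beta)\rfloor$ and $\cost(S,P)\le M\opt_k(P)$;
\item[(ii)] $\sigma(P)/2\le\ell\le\beta\sigma(P)$;
\item[(iii)] $S$ is robust for $P$.
\end{enumerate}
\end{invariant}

\noindent\textbf{The rebuild subroutine:} Algorithm~\ref{alg:rebuild} computes a checkpoint from the previous one and the edits made in between. The constant $c_1$ comes from Claim~\ref{cl:extend} and depends only on $p$. From Line 2 on, costs and attraction refer to $P'$.

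\begin{algorithm}[ht]
\caption{\texttt{Rebuild}$(P,S,\ell)$}\label{alg:rebuild}
\begin{algorithmic}[1]
\STATE Apply the edits to $P$ to obtain $P'$, and let $V$ be the set of edited points
\STATE $T\leftarrow\texttt{Augment}(S\cup V,\lceil c_1M\ell\rceil)$
\STATE Run reverse greedy on $T$ to find the least $\ell'\ge1$ with $\ell'=k$ or $\cost(T_{k-\ell'})>M\cost(T_k)$
\STATE $S'\leftarrow T_{k-\lfloor\ell'/(3\beta)\rfloor}$
\STATE If $|S'|\ge2$, mark each $s\in S'$ that is attracted by a point of $P'\cap B(s,2\rho_{S'}(s)/\Gamma)$
\STATE Obtain $S''$ from $S'$ by replacing each marked $s$ with \texttt{Center}$(s,2\rho_{S'}(s)/\Gamma)$
\STATE \textbf{return} $(P',S'',\ell')$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:rebuild}
Suppose that $(P,S,\ell)$ satisfies Invariant~\ref{inv} and that the number $r$ of edits satisfies $1\le r\le\max\{1,\sigma(P)/2\}$. Then \textup{\texttt{Rebuild}} takes $O(\ell)$ steps, its output satisfies Invariant~\ref{inv}, and the symmetric difference $S\oplus S''$ has size $O(\ell)$.
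\end{lemma}

\noindent\textbf{Handling an edit:} The first checkpoint is $(P_0,S_0,\ell_0):=(\emptyset,\emptyset,k)$. It satisfies the invariant because $\sigma(\emptyset)=k$. Number the edits $1,2,\dots$, and define
\[
t_0:=0,\qquad t_{e+1}:=t_e+r_e,\qquad r_0:=1,\qquad r_e:=\lceil\epsilon\ell_{e-1}\rceil\quad(e\ge1).
\]
For $e\ge1$, \emph{epoch} $e$ consists of the edits $t_e,\dots,t_{e+1}-1$. Let $P_e$ be the input just after edit $t_e$, and let $V_e$ be the set of points touched by the edits $t_{e-1}+1,\dots,t_e$. At the start of epoch $e$ we set $F:=S_{e-1}\cup V_e$. During the epoch we perform two tasks, in this order.
\begin{enumerate}
\item Compute $(P_e,S_e,\ell_e)$ from the previous checkpoint by \texttt{Rebuild}. Edits after $t_e$ are only logged, and do not enter the search trees of Section~\ref{sec:static} in this epoch.
\item Migrate $F$ to $S_e$, one center per step. First replace each point of $F\setminus S_e$ by its projection onto $S_e$. Then add the missing points of $S_e$.
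\end{enumerate}
We execute a sufficiently large constant number of steps per edit. After edit $t$ of the epoch, the \emph{tentative solution} consists of $F$ and the points touched by the edits $t_e+1,\dots,t$.

\begin{lemma}\label{lem:schedule}
Both tasks finish within their epoch. After every edit, the tentative solution has at most $k$ points and costs $O(\opt_k(P))$ on the current input $P$. It changes by $O(1)$ points per edit.
\end{lemma}

\noindent\textbf{Moving the centers into the input:} The tentative solution may contain deleted points. List it as $s_1,\dots,s_q$, with new centers appended at the end. Let $L_1:=P$ be the current input. Let $L_{i+1}$ be $L_i$ without the point of $L_i$ nearest to $s_i$, if $L_i$ is nonempty, and let $L_{i+1}$ be empty otherwise. We output $P\setminus L_{q+1}$.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
The output is a subset of $P$ of size at most $k$. If $x\in P$ is not in the output, then it belongs to every $L_i$, so the point chosen by $s_i$ is within $2d(x,s_i)$ of $x$. The cost is thus at most $2^p$ times that of the tentative solution.

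Store each $L_i$ in a search tree ordered by distance from $s_i$. If two sets have a symmetric difference of size at most one, then this remains true after each loses its minimum under a common order. Hence an edit of $P$, or the addition or removal of a tentative center, changes every $L_i$ by at most one element. It therefore takes one step and changes the output by $O(1)$ points. The theorem now follows from Lemma~\ref{lem:schedule}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rebuild}}

In this subsection, hidden constants do not depend on $M$ unless we write $O_M(\cdot)$. Let $\sigma:=\sigma(P)$ and $\sigma':=\sigma(P')$. Both are positive integers, so Lemma~\ref{lem:slack}(a) gives $\sigma/2\le\sigma'\le2\sigma$. We first show that few centers can be cheap to drop.

\begin{claim}\label{cl:cheap}
Let $Q$ be a weighted set, let $N\subseteq X$ with $2\le|N|\le k$, and let $Z\subseteq N$. If
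\[
\cost(N,Q)+\sum_{s\in Z}w(C_s)\rho_N(s)^p\le L\opt_k(Q)
\]
for some $L\ge1$, then $k-|N|+|Z|=O(L\sigma(Q))$.
\end{claim}

\begin{proof}
Join each center to its nearest other center. No subgraph of this graph has more edges than vertices, so it is $3$-colorable. Remove from $N$ an independent subset of $Z$ of size at least $|Z|/3$. The nearest neighbor of each removed center $s$ remains, and is within $d(x,s)+\rho_N(s)$ of each $x\in C_s$. The remaining set thus costs at most $2^pL\opt_k(Q)$. Lemma~\ref{lem:slack}(c) gives $k-|N|+|Z|/3=O(L\sigma(Q))$.
\end{proof}

The next claim adapts the argument with well-separated pairs from~\cite{FLNS21,BCF25}. Its cost bound does not depend on $M$, which is why errors do not accumulate from one checkpoint to the next.

\begin{claim}\label{cl:extend}
There is a set $A$ with $|A|\le c_1M\ell$ and $\cost(S\cup V\cup A,P')=O(\opt_k(P'))$, where $c_1$ depends only on $p$.
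\end{claim}

\begin{proof}
Since $\sigma\le2\ell$, it suffices to achieve $|A|=O(M\sigma)$. If $P=\emptyset$, take $A=\emptyset$. Otherwise $S\neq\emptyset$. If $|S|=1$, then $k=O(M\sigma)$ by Lemma~\ref{lem:slack}(c), and we let $A$ be optimal for $P'$.

Assume now that $|S|\ge2$, and write $\rho=\rho_S$. Choose $Y\subseteq P$ with $|Y|\le k+r$ and $\cost(Y,P)\le2^p\opt_{k+r}(P)$. Call $s\in S$ \emph{matched} if $d(s,Y)\le\rho(s)/\Gamma$. If $s$ is unmatched, then $\rho(s)\le\Gamma(d(x,S)+d(x,Y))$ for all $x\in C_s$. So Claim~\ref{cl:cheap} applies to the unmatched centers with $L=O(M)$. It shows that the number $\nu$ of matched centers is at least $k-O(M\sigma)$.

Call $o\in Y$ \emph{good} if, for some $s\in S$, we have $d(o,s)\le\rho(s)/\Gamma$ and $o$ is the only point of $Y$ in the private ball of $s$. Let $g$ be the number of good points, and let $A$ consist of the other points of $Y$. The private ball of a matched center contains a good point or at least two points of $Y$. Hence $|Y|\ge2\nu-g$, and
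\[
|A|=|Y|-g\le2(|Y|-\nu)\le2r+O(M\sigma)=O(M\sigma).
\]
Consider a good point $o$ and its center $s$. Every other point of $Y$ is at distance at least $\rho(s)/2-\rho(s)/\Gamma>2\Lambda d(o,s)$ from $o$. So the cell of $o$ with respect to $Y$ contains $P\cap B(o,\Lambda d(o,s))$. By robustness $o$ does not attract $s$, and Lemma~\ref{lem:serve} shows that $s$ serves this cell at a constant-factor loss. Thus $\cost(S\cup A,P)=O(\opt_{k+r}(P))$. By~\eqref{eq:lazy}, $\cost(S\cup V\cup A,P')\le\cost(S\cup A,P)$ and $\opt_{k+r}(P)\le\opt_k(P')$.
\end{proof}

\noindent\textbf{Lines 2--4.} By Claim~\ref{cl:extend} and Lemma~\ref{lem:augment}, $\cost(T,P')=O(\opt_k(P'))$. The set $T$ arises from $S$ by adding at most $J:=r+3\lceil c_1M\ell\rceil$ points. Since $\ell\le\beta\sigma$, we have $J=O(M^3\sigma')$. Lemma~\ref{lem:remove} now gives
\begin{equation}\label{eq:three}
\cost(T_{k-i},P')\le O(M^{3/4})\opt_k(P')\le\frac{M}{2(1+\Lambda)^p}\opt_k(P')\qquad\text{for }0\le i<\sigma'/2,
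\end{equation}
where we fix $M$ large enough for the second inequality to hold.

Since $\opt_k(P')\le\cost(T_k,P')$ and $\sigma'\le k$, no integer below $\sigma'/2$ passes the test in Line 3. So $\ell'\ge\sigma'/2$. By the minimality of $\ell'$, we have $\cost(T_{k-\ell'+1},P')\le M\cost(T_k,P')\le M^2\opt_k(P')$. Lemma~\ref{lem:slack}(c) then gives $\ell'\le1+4\cdot3^pM^2\sigma'\le\beta\sigma'$. This proves part (ii) of the invariant. It also shows that $\lfloor\ell'/(3\beta)\rfloor\le\sigma'/3$, so~\eqref{eq:three} applies to $S'$. Finally, $|S\oplus S'|\le2J+\sigma'=O_M(\ell)$.

\medskip\noindent\textbf{Lines 5--6.} Write $\rho'=\rho_{S'}$. Cells and private balls now refer to $S'$ and $P'$.

\begin{claim}\label{cl:few}
Line 5 marks $O_M(\ell)$ centers.
\end{claim}

\begin{proof}
We may assume $|S|\ge2$, since otherwise $|S'|\le1+|S\oplus S'|$. Private balls are disjoint, so only $O_M(\ell)$ of them meet $(S\oplus S')\cup V$. Let $Z$ be the set of marked centers whose private balls avoid this set.

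Take $s\in Z$, attracted by $o\in P'$ at distance $D\le2\rho'(s)/\Gamma$. Then $s\in S$, and the private ball of $s$ contains no other point of $S$. Hence $\rho_S(s)\ge\rho'(s)/2$. The hull $B(o,\Lambda D)$ lies in the private ball, where $P$ and $P'$ agree. So $o$ belongs to $P$ and attracts $s$ with respect to $P$ as well. As $S$ is robust for $P$,
\[
D>\rho_S(s)/\Gamma\ge\rho'(s)/(2\Gamma).
\]
The points at distance less than $D/2$ from $s$ lie in the hull and outside the core, so they weigh less than the core. The points of $P'$ in the core belong to $C_s$ and are at distance at least $D/2$ from $s$. Thus at least half of the weight of $C_s$ is at distance at least $\rho'(s)/(4\Gamma)$ from $s$, which gives
\[
w(C_s)\rho'(s)^p\le2(4\Gamma)^p\cost(\{s\},C_s).
\]
Summing over $Z$ and applying~\eqref{eq:three} and Claim~\ref{cl:cheap}, we get $|Z|=O(M\sigma')=O_M(\ell)$.
\end{proof}

It follows that $|S\oplus S''|=O_M(\ell)$. Line 5 takes one step, since each point of $P'$ needs to be tested only against its nearest center. The other lines take $O(J+\ell')$ steps, plus $O(1)$ steps per marked center. The total is $O_M(\ell)$ steps.

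It remains to verify (i) and (iii). If $|S'|=1$, then $S''=S'$ and both hold. Otherwise let $s^*$ be the replacement of $s\in S'$, with $s^*=s$ if $s$ is unmarked. By Lemma~\ref{lem:center}, $d(s,s^*)\le8\rho'(s)/\Gamma$ and $s$ does not attract $s^*$. The ball $B(s,\Lambda d(s,s^*))$ lies in the private ball of $s$. Applying Lemma~\ref{lem:serve} to each cell and then using~\eqref{eq:three}, we get $\cost(S'',P')\le M\opt_k(P')$. This proves (i).

The points $s^*$ lie in different private balls, so they are distinct. If $u$ is the nearest neighbor of $s$ in $S'$, then $\rho'(u)\le\rho'(s)$, and so
\[
\rho_{S''}(s^*)\le d(s^*,u^*)\le(1+16/\Gamma)\rho'(s)\le2\rho'(s).
\]
No point of $P'$ within $2\rho'(s)/\Gamma$ of $s^*$ attracts $s^*$. This holds by Lemma~\ref{lem:center} if $s$ is marked, and by Line 5 if it is not. This proves (iii), and hence Lemma~\ref{lem:rebuild}.

\subsection{Proof of Lemma~\ref{lem:schedule}}

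Let $\sigma_e:=\sigma(P_e)$. We show by induction that checkpoint $e$ satisfies Invariant~\ref{inv} and that
\begin{equation}\label{eq:len}
r_e\le\max\{1,4\epsilon\beta\sigma_e\}.
\end{equation}
Both hold for $e=0$. If they hold for $e-1$, then Lemma~\ref{lem:rebuild} applies to the call in epoch $e$, and $\sigma_e\ge\sigma_{e-1}/2$. So checkpoint $e$ satisfies the invariant. Also $r_e\le\max\{1,2\epsilon\ell_{e-1}\}\le\max\{1,2\epsilon\beta\sigma_{e-1}\}$, which implies~\eqref{eq:len}.

Since $|V_e|\le r_{e-1}=O(\ell_{e-1})$, the two tasks take $O(\ell_{e-1})=O(r_e)$ steps, and they finish in time. Each step of the migration changes $F$ by at most two points. At the start of epoch $e$, the set $F$ equals the previous tentative solution together with the point touched by edit $t_e$. This proves the recourse bound.

If $r_e=1$, then after the only edit of the epoch the input is $P_e$ and the tentative solution is $S_e$. The invariant gives the claim. So let $r_e>1$, and put $\sigma:=\sigma_{e-1}$. Then $\epsilon\beta\sigma>1$. For $f\in\{e-1,e\}$ we have $\ell_f\ge\sigma/4$, and therefore
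\begin{equation}\label{eq:room}
r_{e-1}+r_e\le6\epsilon\beta\sigma\le\frac{\sigma}{12\beta}-1\le\Big\lfloor\frac{\ell_f}{3\beta}\Big\rfloor<\sigma_f.
\end{equation}
Throughout the epoch, $|F|\le\max\{|S_{e-1}|+r_{e-1},|S_e|\}$. By~\eqref{eq:room} and part (i) of the invariant, the tentative solution has at most $k$ points.

For each $a\in S_{e-1}\cup V_e$, the set $F$ always contains $a$ or its projection onto $S_e$. By~\eqref{eq:lazy} and~\eqref{eq:proj}, the cost of the tentative solution on the current input $P$ is at most
\[
\cost(F,P_e)=O\big(\cost(S_{e-1}\cup V_e,P_e)+\cost(S_e,P_e)\big)=O\big(\opt_k(P_{e-1})+\opt_k(P_e)\big).
\]
For $f\in\{e-1,e\}$, the input $P$ arises from $P_f$ by some number $i<\sigma_f$ of edits, by~\eqref{eq:room}. Lemma~\ref{lem:slack}(b) and~\eqref{eq:lazy} give $\opt_k(P_f)\le2\opt_{k+i}(P_f)\le2\opt_k(P)$. This completes the proof.

\section{Sparsifying the Input}\label{sec:sparse}

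Let $U$ be a weighted set. A set $P\subseteq U$, with weights of its own, is a \emph{sparsifier} of $U$ if every $S\subseteq X$ with $1\le|S|\le k$ satisfies
\[
\cost(S,P)=O(\cost(S,U))\qquad\text{and}\qquad\cost(S,U)=O(\cost(S,P)+\opt_k(U)).
\]
The first condition implies $\opt_k(P)=O(\opt_k(U))$. Hence an $O(1)$-approximate solution for $P$ is also one for $U$, and a sparsifier of a sparsifier is a sparsifier. A union of sparsifiers of disjoint sets $U^1,U^2,\dots$ is a sparsifier of their union, because $\sum_i\opt_k(U^i)\le\opt_k(\bigcup_iU^i)$.

Fix an integer $\tau\ge k$ and put $K:=k+5\tau$. Let $U_t$ be the input after $t$ edits, with $U_t=\emptyset$ for $t\le0$. A point of $U_t$ \emph{survives} until it is next edited.

\begin{definition}
A \emph{grouping for time $t$} partitions the points of $U_t$ that survive at time $t+2\tau$ into $O(\tau)$ groups. Each group has an \emph{anchor} $a\in X$, and each of its members $x$ has a number $\key(x)\ge d(x,a)$. The grouping is \emph{accurate} if $\sum_xw(x)\key(x)^p=O(\opt_K(U_t))$. It is \emph{in use} at the times $t+2\tau+1,\dots,t+5\tau$.
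\end{definition}

\begin{lemma}\label{lem:group}
Suppose that we have a grouping for every positive multiple of $\tau$. Suppose also that, at each time when a grouping is in use, we are told the surviving weight and the survivor of least key in each of its groups. Then we can maintain a weighted set $P\subseteq U$ of size $O(\tau)$ that is a sparsifier whenever the groupings in use are accurate. Each edit of $U$ causes $O(1)$ edits of $P$ and takes $O(\tau\log(2\tau))$ additional time.
\end{lemma}

\begin{proof}
For each multiple $t$ of $\tau$ we keep $O(\tau)$ \emph{slots}. Each group has a slot, which holds its survivor of least key with the total surviving weight of the group. For $t\le0$ there are no groups. Each of the edits $t+1,\dots,t+5\tau$ also has a slot, which holds the edited point with its new weight until that point is edited again. Slots of weight zero are ignored. An edit changes at most two slots of $t$.

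We switch on the slots of $t$ at an even rate during the times $(t+2\tau,t+3\tau]$, and switch them off during $(t+4\tau,t+5\tau]$. Let $P$ be the sum of all slots that are on. Then $P\subseteq U$, and $P$ undergoes $O(1)$ edits per edit of $U$. At any time, at most three values of $t$ contribute to $P$, and one of them contributes all its slots.

The sum $Q$ of all slots of $t$ arises from the current input $U$ by moving each survivor $x$ a distance of at most $2\key(x)$. If the grouping is accurate, then $E:=\sum_xw(x)(2\key(x))^p$ is $O(\opt_K(U_t))$, which is $O(\opt_k(U))$ by~\eqref{eq:lazy}. We have $\cost(S,Q)\le2^p(\cost(S,U)+E)$ and $\cost(S,U)\le2^p(\cost(S,Q)+E)$. Apply the first inequality to all contributing values of $t$, and the second to the one whose slots are all on.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Here all weights are $1$, and we regard a reinserted point as a new point. Let $\tau:=k+\lceil c\ln n\rceil$ and $\alpha:=\lceil32(5/2)^p\rceil$. We use two sampling bounds, which are variants of results in~\cite{MP02} and~\cite{ADK09}. They are proved in Appendix~\ref{app:sample}.

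\begin{lemma}\label{lem:sample}
Each of the following holds with probability at least $1-e^{-K}$.
\begin{enumerate}
\item[(a)] Let $I$ be a nonempty set of at most $19z$ points, and let $r\ge0$ be the least radius for which some $K$ balls cover all but at most $4z$ of them. Draw $\alpha K$ independent uniform samples from $I$. Then all but at most $8z$ points of $I$ are within $2r$ of a sample.
\item[(b)] Let $Q$ be a nonempty weighted set, and let $A$ initially consist of any one of its points. Repeat $\alpha K$ times, or until the cost is zero: add to $A$ a point $x\in Q$ drawn with probability proportional to $w(x)d(x,A)^p$. Then $\cost(A,Q)\le2\cdot5^p\opt_K(Q)$.
\end{enumerate}
\end{lemma}

\noindent\textbf{The layers:} Let $\tau_i:=2^i\tau$, and let $H=O(\log n)$ be the least integer $H\ge0$ with $\tau_H\ge n$. For $0\le i\le H$ and each multiple $t$ of $\tau_i$, a \emph{job} $(i,t)$ runs during the updates $t+1,\dots,t+\tau_i$. Jobs with $t\le0$ are empty. The \emph{parent} of $(H,t)$ is $(H,t')$ with $t'=t-\tau_H$. For $i<H$, the parent of $(i,t)$ is $(i+1,t')$, where $t'$ is the multiple of $\tau_{i+1}$ in $\{t-2\tau_i,t-3\tau_i\}$. In both cases the parent has finished by time $t$.

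The input $I$ of job $(i,t)$ consists of the points of $U_t$ that were \emph{left over} by its parent or were inserted after time $t'$. It is assembled from the update log and the timestamps of the points. If $|I|\le8\tau_i$, all of $I$ is left over. Otherwise the job draws $\alpha K$ uniform samples from $I$. It leaves over the $8\tau_i$ points farthest from the samples, and assigns every other $x\in I$ to its nearest sample $b(x)$. By induction on $t$, job $(H,t)$ leaves over exactly $U_t$. Every job has $|I|\le8\tau_{i+1}+3\tau_i=19\tau_i$.

Each sample has a doubly linked list of its assigned points, sorted by distance, with a counter for its length. A point left over in layer $0$ forms a list of its own, with $b(x):=x$. Points already deleted are skipped when a list is built, and a deletion unlinks the point from all its lists at once.

Fix a multiple $t$ of $\tau$. Following parents from $(0,t)$ gives a \emph{chain} of jobs $(i,t_i)$ for $0\le i\le H$, with $0\le t-t_i<3\tau_i$. A point $x\in U_t$ enters the chain at the largest $i$ with $x\in U_{t_i}$, and is passed down until it is assigned or is left over in layer $0$. So the chain defines a unique $b(x)$ for every $x\in U_t$.

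\begin{claim}\label{cl:chain}
If the event of Lemma~\ref{lem:sample}(a), with $z=\tau_i$, holds for each job of the chain that draws samples, then $\sum_{x\in U_t}d(x,b(x))^p=O(\opt_K(U_t))$.
\end{claim}

\begin{proof}
Let $Y$ attain $\opt_K(U_t)$. Let $a_1\ge a_2\ge\cdots$ be the distances from the points of $U_t$ to $Y$, padded with zeros. At most $3\tau_i$ input points of job $(i,t_i)$ are missing from $U_t$, and fewer than $\tau_i$ of the others are farther than $a_{\tau_i}$ from $Y$. So the radius $r$ in Lemma~\ref{lem:sample}(a) is at most $a_{\tau_i}$, and the job assigns points only at distance at most $2a_{\tau_i}$. The sum is therefore at most
\[
\sum_i19\tau_i(2a_{\tau_i})^p\le38\cdot2^p\sum_i\ \sum_{\tau_i/2<j\le\tau_i}a_j^p\le38\cdot2^p\opt_K(U_t).\qedhere
\]
\end{proof}

\noindent\textbf{The grouping for time $t$:} We build it during the updates $t+\tau+1,\dots,t+2\tau$. First we read the lengths of the $O(K\log n)$ lists of the chain, and form a weighted set $Q$ by placing each length at the point $b$ that owns the list. If $Q$ is empty, there are no groups. Otherwise we compute a set $A$ as in Lemma~\ref{lem:sample}(b). A point $x$ joins the group of the anchor $a\in A$ nearest to $b(x)$, and has $\key(x):=d(x,b(x))+d(b(x),a)$. Each group is a union of lists, so we only record the anchor of each list.

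The lengths are read at different times. Even so, $Q$ is the image under $b$ of a subset of $U_t$ that contains all survivors at time $t+2\tau$. Under the hypothesis of Claim~\ref{cl:chain}, this gives $\opt_K(Q)=O(\opt_K(U_t))$. If the event of Lemma~\ref{lem:sample}(b) also holds, then the grouping is accurate, since
\[
\sum_x\key(x)^p\le2^p\Big(\sum_{x\in U_t}d(x,b(x))^p+\cost(A,Q)\Big)=O(\opt_K(U_t)).
\]

\noindent\textbf{Update time and recourse:} Job $(i,t)$ takes $O(\tau_i(K+\log n))=O(\tau_iK)$ time, so each layer needs $O(K)$ time per update. The lists of this job are not needed after time $t+8\tau_i$, and we dismantle them over the next $\tau_i$ updates. A point is thus in $O(\log n)$ lists at once. Building a grouping takes $O(K^2\log n)$ time, spread over $\tau=\Omega(K)$ updates. The information required by Lemma~\ref{lem:group} is found in $O(K\log n)$ time per update, by scanning the heads and lengths of the lists.

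We feed the resulting set $P$ to Theorem~\ref{thm:core} with $m=O(\tau)$. We publish the solution once all $O(1)$ edits caused by an update have been processed. The solution is a subset of $U$ of size at most $k$, the recourse is $O(1)$, and the update time is $O(K\log n)=O(k\log n+\log^2n)$. None of this depends on the outcome of the sampling.

\medskip\noindent\textbf{Approximation ratio:} At a given time, the accuracy of the groupings in use follows from at most $3(H+1)$ events of Lemma~\ref{lem:sample}. Each event is determined by the input of one sampling procedure and by that procedure's own random choices, and the input is fixed before these choices are made. The bound $e^{-K}$ on its failure probability therefore holds against an adaptive adversary. So $P$ is a sparsifier with probability at least $1-3(H+1)e^{-K}\ge1-n^{-c}$. The algorithm of Theorem~\ref{thm:core} is correct on every sequence of edits, so earlier failures have no effect. This proves Theorem~\ref{thm:main}.

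\subsection{Proof of Theorem~\ref{thm:det}}

Let $\tau:=k$, and suppose first that $U$ has at most $m\ge\max\{k,2\}$ points. For each multiple $t$ of $\tau$, we use the edits $t+1,\dots,t+\tau$ to bring the search trees of Section~\ref{sec:static} from $U_{t-\tau}$ to $U_t$ and to discard the old centers. If $U_t\ne\emptyset$, we also run \texttt{Augment}$(\{x\},K)$ for some $x\in U_t$. All this takes $O(\tau)$ steps. The cells of the output form a grouping, with the distances to the centers as keys, and it is accurate by Lemma~\ref{lem:augment}. A scan of the points supplies the information required by Lemma~\ref{lem:group}. We thus maintain a sparsifier of size $O(k)$ deterministically, with $O(1)$ edits and $O(m\log m)$ time per edit of $U$.

We now compose these sparsifiers in a tree, as in~\cite{GMMO00,HK20}. Take a tree with fan-out $f:=\lceil n^{\gamma/2}\rceil$ and depth $\lceil2/\gamma\rceil$, whose nodes are created on first use. Each input point occupies its own leaf. Each internal node maintains a sparsifier of the union of its children's sets, and this union has $O(kf)$ points. The depth is constant, so the root holds a sparsifier of the input, and an update causes $O(1)$ edits in the whole tree. We apply Theorem~\ref{thm:core} to the set at the root. The update time is $O(kf\log(kf))=O(kn^\gamma)$, which proves Theorem~\ref{thm:det}.

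\begin{thebibliography}{99}\small
\bibitem{ADK09} A. Aggarwal, A. Deshpande and R. Kannan. Adaptive sampling for $k$-means clustering. APPROX, 2009.
\bibitem{BCF25} S. Bhattacharya, M. Costa and E. Farokhnejad. Fully dynamic $k$-median with near-optimal update time and recourse. STOC, 2025. arXiv:2411.03121.
\bibitem{BCGLP24} S. Bhattacharya, M. Costa, N. Garg, S. Lattanzi and N. Parotsidis. Fully dynamic $k$-clustering with fast update time and small recourse. FOCS, 2024. arXiv:2408.01325.
\bibitem{BCLP23} S. Bhattacharya, M. Costa, S. Lattanzi and N. Parotsidis. Fully dynamic $k$-clustering in $\tilde O(k)$ update time. NeurIPS, 2023. arXiv:2310.17420.
\bibitem{CKY06} M. Chrobak, C. Kenyon and N. E. Young. The reverse greedy algorithm for the metric $k$-median problem. Information Processing Letters, 2006.
\bibitem{CF25} M. Costa and E. Farokhnejad. Deterministic $k$-median clustering in near-optimal time. arXiv:2504.15115, 2025.
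\bibitem{Fan26} C. Fan. Dynamic $k$-median with worst-case update time and recourse. arXiv:2611.17296, 2026.
\bibitem{FLNS21} H. Fichtenberger, S. Lattanzi, A. Norouzi-Fard and O. Svensson. Consistent $k$-clustering for general metrics. SODA, 2021.
\bibitem{FS25} S. Forster and A. Skarlatos. Dynamic consistent $k$-center clustering with optimal recourse. SODA, 2025.
\bibitem{Gon85} T. F. Gonzalez. Clustering to minimize the maximum intercluster distance. Theoretical Computer Science, 1985.
\bibitem{GS26} M. Grilnberger and A. Skarlatos. Adaptive fully dynamic $k$-center clustering with (near-)optimal worst-case guarantees. arXiv:2604.01726, 2026.
\bibitem{GMMO00} S. Guha, N. Mishra, R. Motwani and L. O'Callaghan. Clustering data streams. FOCS, 2000.
\bibitem{HK20} M. Henzinger and S. Kale. Fully-dynamic coresets. ESA, 2020.
\bibitem{JV01} K. Jain and V. V. Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. Journal of the ACM, 2001.
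\bibitem{LHGRJ24} J. {\L}\k{a}cki, B. Haeupler, C. Grunau, V. Rozho\v{n} and R. Jayaram. Fully dynamic consistent $k$-center clustering. SODA, 2024.
\bibitem{MP00} R. R. Mettu and C. G. Plaxton. The online median problem. FOCS, 2000.
\bibitem{MP02} R. R. Mettu and C. G. Plaxton. Optimal time bounds for approximate clustering. UAI, 2002.
\end{thebibliography}

\appendix

\section{Proofs of Lemmas~\ref{lem:center}, \ref{lem:augment} and~\ref{lem:remove}}\label{app:static}

\subsection{Proof of Lemma~\ref{lem:center}}

\begin{claim}\label{cl:peaks}
Two points at distance $\delta>0$ cannot both be $\lambda$-peaks at scales in $[\delta/100,100\delta]$.
\end{claim}

\begin{proof}
The cores have radius at most $0.4\delta$, so they are disjoint. The hulls have radius at least $2.5\delta$, so each hull contains both cores. Each core would then be strictly heavier than the other.
\end{proof}

\paragraph{Running Time.} Fix an iteration $i$ that reaches Line 6, and write $y=y_i$, $z=x_{i+1}$, $r=R_{i+1}$ and $Z=Z_{i+1}$. Let $q$ be the function from this iteration. If $q(y)\le r/7$, then $q(z)\le r/7$. In this case $P\cap B(y,q(y))$ and $P\cap B(z,q(z))$ are subsets of $Z$ with more than $|Z|/2$ points each, so they meet. Otherwise $z=y$. In both cases
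\begin{equation}\label{eq:jump}
d(y_i,x_{i+1})\le2R_{i+1}/7.
\end{equation}
Suppose that the next iteration also finds a peak $y'=y_{i+1}$, and let $D=D_{i+1}\le r$. By~\eqref{eq:jump}, $y'\in B(y,2r)$, and so $Z':=Z_{i+2}=P\cap B(y',0.4D)$ is a subset of $Z$. We claim that $|Z'|\le|Z|/2$.

Suppose first that $q(y)\le r/7$. If $|Z'|>|Z|/2$, then $q(z)\le q(y')\le0.4D$ by the choice of $z$. The set $Z'$ must then meet $B(z,q(z))$, which gives $D\le0.8D$, a contradiction. Suppose next that $q(y)>r/7$. Then $d(y,y')=D$, and $y$ and $y'$ are $\lambda$-peaks at scales $10r$ and $D$. Claim~\ref{cl:peaks} forces $D<r/10$. Hence $Z'\subseteq B(y,0.14r)\subseteq B(y,r/7)$, and this ball contains at most $|Z|/2$ points of $P$.

The sets $Z_i$ are nonempty, so the algorithm terminates. Iteration $0$ takes $O(m\log m)$ time. Iteration $i\ge1$ examines only points of $Z_i$, and takes $O(\log m)$ time for each. The total is $O(m\log m)$.

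\paragraph{Correctness.} Let $s$ be the output, and put $D_i:=0$ for the last iteration. Backward induction with~\eqref{eq:jump} gives $d(x_i,s)\le2D_i$, because $D_i+\frac27R_{i+1}+2R_{i+1}\le2D_i$. In particular $d(x,s)\le4R$.

Suppose that $o\in B(x,R)\cup B(s,R)$ attracts $s$, and let $D:=d(o,s)$. The core of this peak has positive weight, so it contains a point $o'\in P$. For every $E\in[D/4,2D]$, the ball $B(o',E/\lambda)$ contains the core of $o$, and $B(o',\lambda E)$ is contained in its hull. So $o'$ is a $\lambda$-peak at all these scales.

Let $i$ be the first iteration with $D_i<D/8$. Then $d(x_i,s)<D/4$, and so $d(x_i,o')\in[0.7D,1.3D]$. The point $o'$ is a $\lambda$-peak at scale $d(x_i,o')>D_i$, but it was not chosen. Hence $R_i<d(x_i,o')\le1.3D$.

If $i=0$, this gives $R<0.65D$. But $d(o,s)=D$ and $d(o,x)>3D/4$, which contradicts the choice of $o$. If $i\ge1$, then $y_{i-1}$ is a $\lambda$-peak at scale $D_{i-1}=10R_i\in[D/8,13D]$. By~\eqref{eq:jump} it is within $0.4D$ of $x_i$, so $\delta:=d(y_{i-1},o')\in[0.3D,1.7D]$. Since $o'$ is a $\lambda$-peak at scale $\delta$, this contradicts Claim~\ref{cl:peaks}.

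\subsection{Proof of Lemma~\ref{lem:augment}}

Each iteration takes $O(1)$ steps. If the loop stops early, the cost is zero, so assume that it does not. By~\eqref{eq:proj} we may assume $Y\subseteq P$. Let $G:=T_0\cup Y$, and let $v^*$ be the largest value with respect to the final set $T$.

Consider $o\in Y$ and its final radius $r(o)$. A point $x$ with $d(x,o)>r(o)$ has $d(x,T)\le(1+\Theta)d(x,o)$. The points in $B(o,r(o))$ together cost at most $(1+\Theta)^pv^*$ under $T$. Since $T_0\subseteq T$, we get $\cost(T)\le(1+\Theta)^p(\cost(G)+jv^*)$. It remains to show that $jv^*=O(\cost(G))$.

Let $x_a$ be the point chosen in iteration $a$, let $r_a>0$ be its radius at that time, and let $s_a$ be the center added. Values never increase, so $r_a^pW(x_a,r_a)\ge v^*$. We define a point $o_a$, a radius $\delta_a$ and a set $A_a$ as follows.
\begin{itemize}
\item If $d(x_a,Y)>2r_a$, call the iteration \emph{far}. Let $o_a:=x_a$, $\delta_a:=r_a$ and $A_a:=P\cap B(x_a,r_a)$.
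\item Otherwise call it \emph{near}. Choose $o_a\in Y\cap B(x_a,2r_a)$. Let $\delta_a:=d(o_a,s_a)$ and $A_a:=\{x\in P:\delta_a/\Lambda<d(x,o_a)\le\Lambda\delta_a\}$.
\end{itemize}
In both cases $d(o_a,x_a)\le2r_a$, $\delta_a\le10r_a$ and $d(o_a,s_a)\le8\delta_a$. For each $o\in Y$, discard the last near iteration with $o_a=o$, if there is one. At least $2j$ iterations remain.

\paragraph{The Sets $A_a$ Are Heavy.} Every remaining iteration has $\delta_a>0$ and
\begin{equation}\label{eq:heavy}
w(A_a)\delta_a^p\ge v^*.
\end{equation}
This is clear if $a$ is far. If $a$ is near, take a later near iteration $b$ with $o_b=o_a$. Then $\Theta r_b\le d(x_b,s_a)\le2r_b+\delta_a$. Hence $\delta_a\ge r_b$ and $B(x_b,r_b)\subseteq B(o_a,\delta_a/\Lambda)$. By Lemma~\ref{lem:center}, $o_a$ does not attract $s_a$. So $w(A_a)\ge W(o_a,\delta_a/\Lambda)\ge W(x_b,r_b)$, and~\eqref{eq:heavy} follows.

\paragraph{Nearby Iterations Have Different Scales.} Let $B_a:=B(o_a,3\Lambda\delta_a)$, which contains $A_a$. If $a<b$ and $B_a$ meets $B_b$, then
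\[
(\Theta-2)\delta_b/10\le(\Theta-2)r_b\le d(o_b,s_a)\le3\Lambda(\delta_a+\delta_b)+8\delta_a.
\]
Since $\Theta=\Lambda^5$, it follows that
\begin{equation}\label{eq:sep}
\delta_b\le\delta_a/(100\Lambda^2).
\end{equation}

\paragraph{Few Iterations Are Crowded.} Call a remaining near iteration $a$ \emph{crowded} if some $o'\in G$ has $\eta:=d(o_a,o')\in[\delta_a/(2\Lambda),2\Lambda\delta_a]$. Then $o'\in Y$, because $d(o_a,T_0)\ge(\Theta-2)r_a>2\Lambda\delta_a$.

Order $Y$ by a farthest-first traversal~\cite{Gon85}. Let $\kappa(z)$ be the distance from $z\in Y$ to its predecessors, which is infinite for the first point. The points with $\kappa>\eta/3$ form a prefix, and every point of $Y$ is within $\eta/3$ of this prefix. The prefix points nearest to $o_a$ and to $o'$ are therefore distinct, and at most $5\eta/3$ apart. The later of them, $z$, satisfies $\kappa(z)\in(\eta/3,5\eta/3]$ and $d(o_a,z)\le4\eta/3$. Hence $z\in B_a$ and $\kappa(z)\in[\delta_a/(6\Lambda),4\Lambda\delta_a]$. By~\eqref{eq:sep}, two crowded iterations cannot yield the same $z$. So at most $j$ iterations are crowded.

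\paragraph{Charging.} At least $j$ remaining iterations are not crowded. For each of them, every $x\in A_a$ has $d(x,G)\ge\delta_a/(2\Lambda)$. For near iterations this follows from the definition of crowded. For far iterations it holds because $d(x_a,G)>2r_a$. By~\eqref{eq:sep}, the radii $\delta_a$ of the sets $A_a$ that contain a fixed point decrease geometrically. Summing~\eqref{eq:heavy} over these iterations, we obtain
\[
jv^*\le\sum_{x\in P}w(x)\sum_{a:\,x\in A_a}\delta_a^p\le2(2\Lambda)^p\cost(G).
\]

\subsection{Proof of Lemma~\ref{lem:remove}}

Let $j:=k-\sigma+1$ and let $Y$ attain $\opt_j(P)$. By Lemma~\ref{lem:slack}(b), $\cost(Y)\le2\opt_k(P)$. Suppose that the current set $T'$ has $t>j$ centers, and project $Y$ onto $T'$. For $a,b\ge0$ we have $(a+2b)^p\le\frac54a^p+O(b^p)$. So~\eqref{eq:proj} gives a constant $C$ with
\[
\cost(\pi(Y))-\cost(T')\le\tfrac14\big(\cost(T')+C\opt_k(P)\big).
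\]
The left side is the sum over $s\in T'$ of the nonnegative terms $\cost(\pi(Y),C_s)-\cost(T',C_s)$. At least $t-j$ centers lie outside $\pi(Y)$, and removing one of them increases the cost by at most its term. The greedy removal therefore multiplies $\cost(T')+C\opt_k(P)$ by at most $1+1/(4(t-j))$.

On the way from $T$ to $T_{k-i}$, the numbers $t-j$ are distinct integers in $[\sigma/2,J+\sigma]$. Their reciprocals sum to at most $1+\ln(2+2J/\sigma)$. Hence the product of the factors is $O((1+J/\sigma)^{1/4})$.

\section{Proof of Lemma~\ref{lem:sample}}\label{app:sample}

Let $q:=\frac14(2/5)^p$. In each part we define a kind of progress that can occur at most $K$ times. We show that, until the conclusion holds, each sample makes progress with conditional probability at least $q$. The failure probability is then at most $\Pr[\mathrm{Bin}(\alpha K,q)\le K]$. Since $\alpha q\ge8$, the Chernoff bound shows that this is at most $e^{-K}$.

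For (a), partition the points covered by the $K$ balls into at most $K$ classes of diameter at most $2r$. A sample makes progress if it is the first in its class. If the conclusion does not yet hold, then the classes without a sample contain more than $4z$ points. The next sample then makes progress with probability at least $4/19\ge q$.

For (b), fix a solution that attains $\opt_K(Q)$. For each of its centers $o$ with a nonempty cell $C_o$, define $r_o$ by $\cost(\{o\},C_o)=w(C_o)r_o^p$, and let $D_o:=d(o,A)$. Minkowski's inequality gives $\cost(A,C_o)\le w(C_o)(r_o+D_o)^p$. Call $o$ \emph{settled} if $D_o\le4r_o$. A sample makes progress if it settles a new center.

The cells of the settled centers cost at most $5^p\opt_K(Q)$ in total. So, if the conclusion does not yet hold, the next sample lies in the cell of an unsettled center $o$ with probability at least $1/2$. Such a cell costs at most $w(C_o)(5D_o/4)^p$. By Markov's inequality, at least half of its weight is within $2r_o$ of $o$, and these points are at distance at least $D_o/2$ from $A$. They thus carry a fraction at least $\frac12(2/5)^p$ of the cost of the cell, and sampling any of them settles $o$. The probability of progress is therefore at least $q$.

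\end{document}
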